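\documentclass[final]{amsart}
\usepackage{geometry}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}

\newcommand{\eps}{\epsilon}
\newcommand{\bR}{\mathbb R}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cW}{\mathcal W}

\begin{document}

\title[Self-replication in the Gray--Scott model]{Self-replication of pulses in the Gray--Scott model:\\ The strongly fed regime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a single pulse of the one-dimensional Gray--Scott model can generate arbitrarily many pulses. The model has constant coefficients and is taken in a singular limit of strong feed and slow activator diffusion. The pulse first splits into two traveling pulses, whose profile and speed we determine. Their tails converge to a solution of a reaction-diffusion-ODE system, and our main result is that the number of tall, separated peaks of this solution is unbounded in time. The proof rests on a spectral gap for the front of cubic autocatalysis with a quasi-steady substrate, a unique continuation principle for the set on which the activator survives, and an obstruction to the growth of the voids between pulses. It uses no spectral hypothesis and no numerical computation.
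\end{abstract}

\maketitle

\section{Introduction}

A pattern of $N$ interacting pulses can often be described by $N$ ordinary differential equations for their positions. For semi-strong interactions this reduction is justified in \cite{DKPr,BDKP}, up to the time at which the configuration leaves an admissible set. The reduction says nothing about events that change $N$. The best known of these is self-replication, in which one pulse gives rise to many. During such an event the solution is far from the $N$-pulse manifolds, and the equations in which it was discovered have no comparison principle and no known Lyapunov functional.

The standard example is the Gray--Scott model
\begin{equation}\label{GS}
U_t=U_{xx}+A(1-U)-UV^2,\qquad V_t=DV_{xx}-BV+UV^2,\qquad x\in\bR .
\end{equation}
Its background state $(1,0)$ is stable for all $A,B,D>0$, so pulses cannot grow out of small disturbances. We prove that \eqref{GS} has self-replicating solutions when the feed parameter $\sqrt A/B$ is large and $D$ is small.

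With the universal constant $c\in(1,\frac54)$ of Proposition \ref{P:front} below, put
\[
\eps=\frac{cB}{\sqrt A},\qquad \tau=\frac BA,\qquad a=c\sqrt{\frac{D}{\tau\eps^3}},\qquad \sigma=\frac{a\eps}{c},\qquad u_\infty=\frac a{\sigma^2}.
\]
Measure time in units of $1/B$ and length in units of $a\tau$, and set $u=u_\infty U$, $v=a\tau V$. Then \eqref{GS} is equivalent to
\begin{equation}\label{uv}
\tau\sigma^2u_t=u_{xx}-\sigma^2u+a-uv^2,\qquad v_t=\eps v_{xx}-v+uv^2 .
\end{equation}
The substrate $u$ diffuses rapidly and is weakly damped. For fixed $a$ and $\tau$, the limit $\eps\to0$ corresponds to $A\sim B\sim D^{2/3}\to0$.

\subsection{Prior results on self-replication}

Self-replication was found numerically by Pearson \cite{Pearson}, observed experimentally in \cite{LMPS}, and analyzed in one dimension by matched asymptotics in \cite{RPP}. The rigorous theory that followed mostly concerns stationary or slowly moving pulses: their existence and stability \cite{DKZ,DGK}, and the bifurcations in which they disappear \cite{DKPe}. Nishiura and Ueyama \cite{NU} explained replication by a hierarchy of folds joined by connecting orbits, which they computed numerically. Ei, Nishiura and Ueda \cite{ENU} studied weakly interacting pulses near such a fold, under hypotheses on the fold. In the semi-strong regime the conditions of \cite{NU} were checked by asymptotics and numerics in \cite{KWW}; see \cite{GVCW} for recent work of this kind. Carter, Rademacher and Sandstede \cite{CRS}, who analyze the spectra of the pulses involved in replication in the FitzHugh--Nagumo system, note that for \eqref{GS} even the connection from one pulse to two has only been established numerically. We know of no earlier proof that a solution of \eqref{GS} replicates.

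The scenario closest to ours is that of Muratov and Osipov \cite{MO}. They constructed traveling spikes by formal asymptotics, and saw in simulations that a traveling spike can split repeatedly from its tail while keeping its speed. In our regime the head of such a spike is a front of the cubic autocatalytic reaction. The existence of these fronts for unequal diffusivities is studied in \cite{BN,CQ}, and their stability for nearly equal diffusivities in \cite{FG}. We need stability in the limit of an infinite ratio of diffusivities. The tail is governed by a system in which the activator does not diffuse. For systems of that type, instability of stationary patterns is proved in \cite{MKS}, and growth of spikes in the shadow limit in \cite{MHKS}.

\subsection{Presentation of the main results}

Our first result provides the head of the traveling pulses.

\begin{proposition}[The leading front]\label{P:front}
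There are $c\in(1,\frac54)$ and positive functions $U_*,V_*$, with $V_*$ decreasing and $V_*(0)=\frac34$, such that
\begin{equation}\label{front}
U_*''=U_*V_*^2,\qquad V_*''+cV_*'+U_*V_*^2=0 .
\end{equation}
As $y\to-\infty$, $U_*\asymp1-V_*\asymp e^y$. As $y\to+\infty$, $U_*=cy+O(1)$ and $V_*\asymp e^{-cy}$.
\end{proposition}

We fix the front constructed in Section 2. The initial state is one narrow pulse whose flanks have this shape.

\begin{definition}\label{D:adm}
A sequence of parameters and of even, continuous initial data for \eqref{uv} is \emph{admissible} if $\eps\to0$, $a\to a_0\in[0,\infty)$, $\tau$ is bounded, and, uniformly in $x$,
\[
v(x,0)=\frac{1+o(1)}{\eps}V_*\Big(\frac{|x|}\eps-\ell\Big),\qquad
u(x,0)=(1+o(1))\,u_\infty\Big(1-e^{-U_*(|x|/\eps-\ell)/u_\infty}\Big),
\]
where $\ell\to\infty$ and $\eps\ell\to0$.
\end{definition}

The activator left behind by the fronts takes a time $|\ln\eps|$ to decay to order one. Its further evolution is described by the \emph{wake equation}
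\begin{equation}\label{wake}
v_t=-v+uv^2,\qquad -u_{xx}+uv^2=a_0,\qquad \lim_{t\to-\infty}e^{t-|x|/c}\,v(x,t)=1,
\end{equation}
with $u(\cdot,t)$ bounded. Lemma \ref{L:wake} constructs its solution $(u^0,v^0)$ on $\bR\times\bR$.

\begin{theorem}[Pulse splitting]\label{T:split}
Fix an admissible sequence and $t_*\in\bR$. For small $\eps$ there is a function $\xi(t)$ with $\xi(0)=o(1)$ such that, uniformly for $x\in\bR$ and $0\le t\le|\ln\eps|+t_*$,
\begin{equation}\label{profile}
\dot\xi=c+o(1),\qquad \eps v(x,t)=V_*\Big(\frac{|x|-\xi(t)}\eps\Big)e^{-(\xi(t)-|x|)_+/c}+o(1).
\end{equation}
Moreover $v(x,|\ln\eps|+t)\to v^0(x,t)$ locally uniformly in $(x,t)$.
\end{theorem}

Thus the pulse splits into two, which move apart with speeds $\pm c$. Since $a$ may tend to zero at any rate, this includes the usual semi-strong limit in which $\tau$ is bounded, $\sqrt A/B$ is large and fixed, and $D\to0$.

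For $H>1$ and a continuous function $f$, let $\cN_H(f)$ be the number of connected components of $\{f>1/H\}$ on which $f$ exceeds $H$ somewhere. It counts peaks higher than $H$ that are separated by valleys no higher than $1/H$. Admissible data have $\cN_H(v(\cdot,0))=1$ for small $\eps$. Our main result is the following.

\begin{theorem}[Self-replication]\label{T:main}
For all $a_0>0$, $H>1$ and $N\in\mathbb N$ there is a time $t_*$ such that, along every admissible sequence with $a\to a_0$,
\[
\cN_H\big(v(\cdot,|\ln\eps|+t_*)\big)\ge N\qquad\text{for all sufficiently small }\eps .
\]
\end{theorem}

We obtain the peaks and valleys with strict inequalities, so they persist under small perturbations. Hence for each $N$ there is an open set of parameters $(A,B,D)$ and of single-pulse data, not necessarily even, from which \eqref{GS} produces at least $N$ pulses. Theorem \ref{T:main} follows at once from Theorem \ref{T:split} and the next result, applied with $2H$ in place of $H$.

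\begin{theorem}[Break-up of the wake]\label{T:wake}
Let $a_0>0$. Then $\sup_t\cN_H(v^0(\cdot,t))=\infty$ for every $H>1$. If $u^0$ is bounded on $\bR\times\bR$, then in addition $\cN_H(v^0(\cdot,t))\to\infty$ as $t\to\infty$, and $v^0(\cdot,t)\to0$ locally uniformly outside a closed set of measure zero.
\end{theorem}

\begin{remark}
By Lemma \ref{L:wake}, $\cN_H(v^0(\cdot,t))$ is bounded on every interval $(-\infty,t_*]$. New pulses are therefore born at arbitrarily late times.
\end{remark}

\begin{remark}
The order of the quantifiers matters: $\eps$ is chosen after $N$ and $H$. Also, at the time of observation the new pulses are much lower than the two leading ones. We do not follow their relaxation to a definite profile. Section 8 returns to these points.
\end{remark}

Section 2 constructs the front, and Section 3 proves a spectral gap for it. Section 4 shows that the solution of \eqref{uv} follows the front adiabatically. Theorem \ref{T:split} is proved in Section 5 and Theorem \ref{T:wake} in Section 6. Two lemmas used in Section 6 are proved in Section 7.

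\subsection{Notation}

The letters $C$ and $b$ denote large and small positive constants, which may change from line to line, and $f\asymp g$ means $bg\le f\le Cg$. In Sections 4 and 5, $o(1)$ refers to the admissible sequence and is uniform in time. We write
\[
\langle f,g\rangle=\int_\bR e^{cy}fg\,dy,\qquad \|f\|^2=\langle f,f\rangle,\qquad E_\kappa(x)=e^{\kappa|x|/c},
\]
and $L^2_c$, $H^1_c$ for the corresponding weighted spaces. For an interval $I=(l,r)$ we put $\pi_I(x)=\frac12(x-l)(r-x)$ and $d_I(x)=\operatorname{dist}(x,\bR\setminus I)$. Other symbols are local to the argument in which they are introduced.

\section{Construction of the Leading Front}

In Sections 2 and 3 we drop the asterisks. For $c\in[1,\frac54]$ consider
\begin{equation}\label{3d}
U''=UV^2,\qquad V'=c(1-V)-U',
\end{equation}
whose solutions satisfy \eqref{front}. The rest point $(U,U',V)=(0,0,1)$ has eigenvalues $1,-1,-c$. We follow the branch of its unstable manifold with $U\sim e^y$. Near $-\infty$ it is a convergent power series in $e^y$ that depends continuously on $c$. Put
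\[
s=-\frac{V'}V,\qquad r=c-s,\qquad q=\frac{U'}U,\qquad p=UV,\qquad \lambda=\frac{s'}{sr}.
\]
Then $s'=p-sr$, and
\begin{equation}\label{rel}
p=(1+\lambda)sr,\qquad p'=p(q-s),\qquad q'=V^2-q^2,\qquad \lambda'=(1+\lambda)\big(q-s-\lambda(r-s)\big).
\end{equation}
Near $-\infty$ we have $s>0$, $s'=s+O(s^2)$ and $V=1-s+O(s^2)$. Substitution in \eqref{rel} gives
\begin{equation}\label{lamexp}
q=1-\tfrac23s+O(s^2),\qquad \lambda=\frac1c+\frac{(1+c)(6-5c)}{3c^2(2+c)}\,s+O(s^2).
\end{equation}
As long as $\lambda\in[\frac45,1]$, the equation $s'=\lambda s(c-s)$ keeps $s$ in $(0,c)$. Then $0<V<1$ and $0<q<1$, and the solution can be continued.

\begin{lemma}\label{L:exit}
If $\frac45<\lambda<1$ on $(-\infty,y_1)$ and $\lambda(y_1)\in\{\frac45,1\}$, then $\lambda'(y_1)\ne0$.
\end{lemma}

\begin{proof}
Integrating $(U'^2-U^2V^2)'=2p^2s$ and using $s$ as the variable of integration, we find
\[
K:=\frac{q^2}{V^2}-1=\frac2{p^2}\int_0^s\frac{(1+\lambda)^2}{\lambda}\,\tilde s^2(c-\tilde s)\,d\tilde s
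=\frac{\Lambda}{(1+\lambda)^2}\,\frac{s(4r+s)}{6r^2},
\]
where $\Lambda\in[4,\frac{81}{20}]$ is an average of $(1+\lambda)^2/\lambda$. Also $-q'=q^2K/(1+K)$. Suppose that $\lambda'(y_1)=0$. Then at $y_1$
\[
q=s+\lambda(r-s),\qquad \lambda''=(1+\lambda)\big(q'+(2\lambda-1)\lambda sr\big).
\]
If $\lambda=\frac45$, then $q=(4r+s)/5$ and $K\ge s(4r+s)/(5r^2)$, so
\[
-q'\ge\frac{s(4r+s)^3}{25(5r^2+4rs+s^2)}>\frac{12}{25}sr .
\]
Hence $\lambda''<0$, which is impossible at a first contact from above. If $\lambda=1$, then $q=r$ and $K\le s(4r+s)/(5r^2)$, so
\[
-q'\le\frac{r^2s(4r+s)}{5r^2+4rs+s^2}<sr .
\]
Hence $\lambda''>0$, which is impossible at a first contact from below.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:front}]
For $c\in(1,\frac54)$ the function $\lambda$ starts in $(\frac45,1)$. By Lemma \ref{L:exit}, the set of $c$ for which it first leaves through $1$ is open, and so is the set for which it first leaves through $\frac45$. The coefficient of $s$ in the expansion \eqref{lamexp} of $\lambda$ is positive at $c=1$ and negative at $c=\frac54$. So the first set contains all $c$ near $1$, and the second all $c$ near $\frac54$. The sets are disjoint, so some $c$ lies in neither. For this $c$,
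\begin{equation}\label{lam}
\tfrac45<\lambda<1\qquad\text{on }\bR .
\end{equation}
Therefore $s\to c$ exponentially at $+\infty$, $V\asymp e^{-cy}$, and $U'=c(1-V)+sV\to c$ exponentially. A translation gives $V(0)=\frac34$.
\end{proof}

\section{The Linearization and its Spectral Gap}

Let $G$ be the inverse of $-\partial_y^2+V^2$ whose kernel is $U(y)U(y')\int_{\max(y,y')}^\infty U^{-2}$. This kernel is $O(e^{-|y-y'|})$ if $y,y'\le0$. It is $O(e^{\min(y,y')})$ if $y,y'$ have opposite signs, and $O(1+\min(y,y'))$ if both are positive. Since $c<\frac54$, the kernel of $e^{cy/2}V^2Ge^{-cy/2}$ is $O(e^{-|y-y'|/4})$, so $V^2G$ is bounded on $L^2_c$. With the substrate eliminated, the linearization about the front is
\[
\cL w=w''+cw'+2pw-V^2G(2pw).
\]
Differentiating \eqref{front} gives $U'=-G(2pV')$ and $\cL V'=0$. The operator $\cL$ is not self-adjoint: its local part is symmetric for the weight $e^{cy}$, and its nonlocal part for the weight $U/V$. The enclosure \eqref{lam} shows that these weights are close enough to being proportional.

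\begin{proposition}\label{P:gap}
If $w\in H^1_c$ and $\langle w,V'\rangle=0$, then $\langle\cL w,w\rangle\le-\frac1{25}\|w\|^2$.
\end{proposition}

\begin{proof}
Put $\zeta=2s/c-1$ and $k=1-\zeta^2$, and let $y_0$ be the zero of $\zeta$. Let $m=m_0e^{cy}V^2$, with the constant $m_0$ chosen so that $m(y_0)=c^2/2$, and write $|f|_m^2=\int mf^2$. We have $\zeta'=\lambda ck/2$ and $(\ln m)'=-c\zeta=(\ln k)'/\lambda$. Thus \eqref{lam} gives
\begin{equation}\label{mp}
\tfrac12c^2k^{5/4}\le m\le\tfrac12c^2k,\qquad \tfrac9{20}c^2k\le p=\tfrac14(1+\lambda)c^2k\le\tfrac12c^2k .
\end{equation}

\emph{Step 1: Decomposition.} Write $w=V\Theta$ and $\Theta=\theta+\alpha s$, with the constant $\alpha$ chosen so that $\theta(y_0)=0$. Since $V'=-Vs$, the orthogonality condition gives $|\theta|_m^2=|\Theta|_m^2+\alpha^2|s|_m^2$. Define $\phi$ by $U\phi=-G(2pV\theta)$. Testing the equation for $U\phi$ against $U\phi$ and against $U'$ gives
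\begin{equation}\label{tests}
\int p^2\theta\phi\le-\frac12\int p^2\phi^2,\qquad \int p^2(s\phi+q\theta)=0 .
\end{equation}
The local part of $\cL$ maps $V$ to $pV$ and $Vs$ to $pqV$. As $\cL w=\cL(V\theta)$, it follows that
\[
m_0\langle\cL w,w\rangle=-\int m\theta'^2+\int mp\theta^2+\int mp(\Theta\phi+\alpha q\theta).
\]
In the last integral write $m=p+\Delta$. By \eqref{tests}, Young's inequality and $0<q<1$,
\begin{equation}\label{form}
m_0\langle\cL w,w\rangle\le-\int m(\theta'^2-p\theta^2)+\frac12\int\Delta^2\Theta^2+|\alpha|\int|\Delta|\,p\,|\theta| .
\end{equation}

\emph{Step 2: A Hardy inequality.} Let $g=c\big(\frac{2k}{5\zeta}+\frac\zeta8\big)$. Since $\theta(y_0)=0$, expanding $\int m(\theta'-g\theta)^2\ge0$ gives $\int m\theta'^2\ge\int m(-g'+c\zeta g-g^2)\theta^2$. Here
\[
-g'-p=c^2k\Big[\lambda\Big(\frac{1+\zeta^2}{5\zeta^2}-\frac5{16}\Big)-\frac14\Big]
\]
is increasing in $\lambda$. Inserting $\lambda=\frac45$, we get $-g'+c\zeta g-g^2-p\ge c^2(\frac3{25}k+\frac7{64}\zeta^2)\ge\frac7{64}c^2$. Hence
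\begin{equation}\label{hardy}
\int m(\theta'^2-p\theta^2)\ge\tfrac7{64}c^2|\theta|_m^2 .
\end{equation}

\emph{Step 3: The error terms.} We claim that
\begin{equation}\label{Delta}
\Delta^2/m\le c^2/50,\qquad p\Delta^2/m\le c^4/400 .
\end{equation}
Where $p\le m$, \eqref{mp} gives $|\Delta|\le m/10$, and the claim follows. Where $m=zp$ with $z<1$, it gives $k\le z^4$, so $\Delta^2/m\le\frac12c^2z^3(1-z)^2$ and $p\Delta^2/m\le\frac14c^4z^7(1-z)^2$. The maxima, at $z=\frac35$ and $z=\frac79$, satisfy \eqref{Delta}.

Next, $p\,dy=(1+1/\lambda)\,ds$ and $(ms)'=m(p-s^2)$. Therefore
\[
\int p\le\frac{9c}4,\qquad |s|_m^2=\int mp\ge c^2\int_0^ck^2\,ds=\frac{8c^3}{15}.
\]
With \eqref{Delta} this gives $\int\Delta^2p^2/m\le\frac{27}{2560}c^2|s|_m^2\le(0.103\,c^2|s|_m)^2$. Finally $|\alpha||s|_m|\theta|_m\le|\theta|_m^2-\frac12|\Theta|_m^2$. So the right side of \eqref{form} is at most
\[
c^2\Big(-\tfrac7{64}|\theta|_m^2+0.01\,|\Theta|_m^2+0.103\big(|\theta|_m^2-\tfrac12|\Theta|_m^2\big)\Big)\le-\tfrac1{25}|\Theta|_m^2=-\tfrac{m_0}{25}\|w\|^2. \qedhere
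\]
\end{proof}

\section{Adiabatic Stability of the Leading Front}

Fix an admissible sequence. From now on $y=x/\eps$, $U=u$ and $V=\eps v$. In this section only, $t$ denotes the fast time $t/\eps$. With $\rho=\eps\sigma$, the system \eqref{uv} becomes
\begin{equation}\label{fast}
DU_t=U_{yy}-UV^2+\rho(c-\rho U),\qquad V_t=V_{yy}-\eps V+UV^2 ,
\end{equation}
where $\rho=O(\eps^2)$ and $D=\tau\sigma\rho=o(\rho)$. The solution is even and positive, and $U\le2u_\infty$. It exists as long as $V$ remains bounded.

\begin{proposition}\label{P:head}
Suppose that $V\le2$ on an interval $[0,t_1]$ with $\eps t_1\le2|\ln\eps|$. Then on this interval there is a $C^1$ function $X$ with $X(0)=\ell+o(1)$ and $\dot X=c+o(1)$ such that, in the variable $z=y-X(t)$, $(U,V)\to(U_*,V_*)$ locally uniformly in $z$ and uniformly in $t$. Moreover $V\le Ce^{-cz/2}$, and
\begin{equation}\label{screen}
U\le Ce^{z/8}\qquad\text{for }-\min(X,16|\ln\eps|)\le z\le0 .
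\end{equation}
\end{proposition}

\begin{proof}
Put $w(z,t)=V(z+X(t),t)-V_*(z)$. By the implicit function theorem, the condition $\langle w,V_*'\rangle=0$ defines a $C^1$ function $X$ as long as $\|w\|$ is small, with $X(0)=\ell+o(1)$, $\dot X(0)=c+o(1)$ and $\|w(0)\|=o(1)$. Let $C_1=4+4\sup e^{cz/2}V_*$, and let $\eta>0$ be small. We work on the largest subinterval $[0,t_2]$ on which
\begin{equation}\label{boot}
\|w\|\le\eta,\qquad |\dot X-c|\le c/4,\qquad V|_{z=0}\ge\tfrac12,\qquad V\le C_1e^{-cz/2},
\end{equation}
and we improve each of these bounds. Constants do not depend on $\eta$.

\emph{Step 1: Barriers.} On $|y|\le X$ the function $\frac12e^{-2\eps(X-|y|)/c}$ is a subsolution of $V_t=V_{yy}-\eps V$, so it bounds $V$ from below. In particular $V\ge\frac14$ on the strip $S=\{X-3\eps^{-1/2}\le|y|\le X\}$.

Let $h(z)=(1-e^{-\rho z})/\rho$, so that $U(y,0)=(1+o(1))\,c\,h(U_*(|y|-\ell)/c)$. Choose $c_-<c<c_+$ converging to $c$ more slowly than this error and than $D/\rho$. Let $M=C+\max_tU(X(t)-1,t)$, with $C$ large enough to dominate the initial data in the comparisons that follow. The functions
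\[
M+c_+h(z+1)\quad(z\ge-1),\qquad M+\tfrac12c\rho\big((X-1)^2-y^2\big)\quad(|y|\le X-1)
\]
are supersolutions for $U$. Since $\rho X=o(1)$, we get $U\le M+C(1+|z|)$ everywhere. On $-2\le z\le0$ we may then compare with
\[
(M+C)\frac{\cosh((z+1)/8)}{\cosh(1/8)}+16c\rho .
\]
This gives $M\le C+(M+C)/\cosh\frac18$, so $M\le C$. On $S$ the supersolution
\[
Ce^{-X/8}\cosh(y/8)+16c\rho+C\eps^{-1}e^{-(|y|-X+3\eps^{-1/2})/8}
\]
now yields \eqref{screen}. For $z\ge0$ we have $UV^2\le Ce^{-z/2}$, so $c_-h(z)-C(2-e^{-z/2})$ is a lower barrier. Altogether,
\begin{equation}\label{Ubd}
U\le C(1+|z|)\ \text{ on }\bR,\qquad c_-h(z)-C\le U\le c_+h(z)+C\ \text{ for }z\ge0 .
\end{equation}

\emph{Step 2: The substrate is quasi-steady.} Take any sequence of times $t_\eps\in[0,t_2]$. The reaction terms are locally bounded in $z$. By parabolic estimates and the convergence of the data, along a subsequence $V(X(t_\eps)+z,t_\eps+Ds)$ converges locally uniformly, for $s\le0$, to a function $V_\infty(z)$ independent of $s$. It satisfies $V_\infty\ge\frac12$ on $z\le0$ and decays exponentially at $+\infty$. Let $U_\infty$ be the solution of $U_\infty''=V_\infty^2U_\infty$ that decays at $-\infty$ and has slope $c$ at $+\infty$.

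Along a further subsequence, $U(X(t_\eps)+z,t_\eps+Ds)$ converges to a solution of
\begin{equation}\label{linU}
U_s=U_{zz}-V_\infty^2U
\end{equation}
which differs from $U_\infty$ by a bounded function, by \eqref{screen} and \eqref{Ubd}. We claim that it equals $U_\infty$. If $t_\eps/D$ is bounded, then $V_\infty=V_*$ and the initial value is $U_*=U_\infty$, so the claim holds. If $t_\eps/D\to\infty$, the difference is a bounded solution of \eqref{linU} on $s\le0$. Such a solution vanishes. Indeed, the solution of \eqref{linU} with initial value $1$ decreases to a bounded convex steady state, which must be zero, and the comparison principle applies.

\emph{Step 3: The equation for $w$.} Put $p=U_*V_*$ and $f=(V^2-V_*^2)U=(V+V_*)Uw$. In each limit of Step 2 the function $U_\infty-U_*$ is bounded and solves $(-\partial_z^2+V_*^2)(U_\infty-U_*)=-f_\infty$, so it equals $-Gf_\infty$. By dominated convergence and the boundedness of $V_*^2G$,
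\[
\|V_*^2(U-U_*+Gf)\|=o(1).
\]
Let $\delta>0$. If $\eta$ and $\eps$ are small enough, then $|(V+V_*)U-2p|\le\delta$ for $z\ge-\min(X,16|\ln\eps|)$. For large $|z|$ this follows from \eqref{screen}, \eqref{boot} and \eqref{Ubd}. For bounded $z$ it follows from Step 2, applied to a sequence with $\eta\to0$. The remaining values of $z$ contribute $o(1)$ to the weighted norm, so $\|f-2pw\|\le\delta\|w\|+o(1)$. Since $UV^2-U_*V_*^2=f+V_*^2(U-U_*)$, we arrive at
\[
w_t=\cL w+(\dot X-c)(V_*'+w_z)+R,\qquad \|R\|\le C\delta\|w\|+o(1).
\]

\emph{Step 4: Closing the estimates.} Pairing with $V_*'$ and integrating by parts gives $|\dot X-c|\le C\|w\|+o(1)$. Pairing with $w$, and using $\langle w_z,w\rangle=-\frac c2\|w\|^2$ and Proposition \ref{P:gap}, gives
\[
\frac12\frac d{dt}\|w\|^2\le-\Big(\frac1{25}-C\delta-C\eta\Big)\|w\|^2+o(1).
\]
Fix $\delta$ and then $\eta$ small. It follows that $\|w\|=o(1)$ and $\dot X=c+o(1)$. Every limit in Step 2 is therefore $(U_*,V_*)$, and in particular $V|_{z=0}=\frac34+o(1)$. Choose $z_1$ so large that $UV\le c^2/8$ for $z\ge z_1$. For $z\le z_1$ we have $V\le\frac12C_1e^{-cz/2}$, by the convergence and the bound $V\le2$. For $z\ge z_1$ this function is a supersolution of the linear equation $V_t=V_{zz}+\dot XV_z+\frac{c^2}8V$, so the bound holds there too. All of \eqref{boot} has been improved, and so $t_2=t_1$.
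\end{proof}

\section{Reduction to the Wake Equation}

We shall use the following barrier. Given $b,\kappa,\kappa',T_*>0$, put $g_{\kappa'}=\min(E_{-\kappa'},E_{-\kappa'}(R))$ with $R$ large. Then $g_{\kappa'}\asymp E_{-\kappa'}$ and, in the sense of distributions,
\begin{equation}\label{barrier}
-T^2g_{\kappa'}''+bE_\kappa g_{\kappa'}\ge\tfrac b2E_\kappa g_{\kappa'}\qquad(0<T\le T_*).
\end{equation}

\subsection{Solution of the wake equation}

In terms of $T=e^t$, $\Psi=1/(Tv)$ and $\tilde u=u/T^2$, the problem \eqref{wake} reads
\begin{equation}\label{Psi}
\Psi_T=-\tilde u,\qquad -T^2\tilde u_{xx}+\Psi^{-2}\tilde u=a_0,\qquad \Psi|_{T=0}=E_{-1}.
\end{equation}

\begin{lemma}\label{L:wake}
The problem \eqref{Psi} has a unique solution with $\ln(\Psi E_1)\in C([0,\infty);C_b(\bR))$. On every bounded interval of $T$, the function $\ln\Psi$ is uniformly Lipschitz in $x$, and
\[
0\le\tilde u\le CE_{-2},\qquad |\tilde u_x|\le CE_{-2},\qquad |u_t|\le C .
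\]
\end{lemma}

\begin{proof}
If $0<\Psi\le CE_{-1}$, the elliptic equation has a unique bounded solution, and $0\le\tilde u\le CE_{-2}$ by \eqref{barrier}. If $\Psi_1,\Psi_2\asymp E_{-1}$, the same barrier applied to the difference gives
\begin{equation}\label{lip}
|\tilde u_1-\tilde u_2|\le C\|\ln\Psi_1-\ln\Psi_2\|_\infty E_{-2}.
\end{equation}
So $(\ln\Psi)_T=-\tilde u/\Psi$ is a locally Lipschitz differential equation on the affine space $-|x|/c+C_b(\bR)$, and it has a unique maximal solution. Translates of this solution are solutions in the same space. Gronwall's inequality therefore gives the Lipschitz bound on $\ln\Psi$, and \eqref{lip} gives the bound on $\tilde u_x$. Comparing two times in the same way gives the bound on $u_t$.

Suppose that the maximal time is finite. Since $\Psi\le E_{-1}$, the bound $\tilde u\le CE_{-2}$ holds up to that time, and so $\Psi\ge\frac12E_{-1}$ for large $|x|$. From $u\ge0$ and $u_{xx}\ge-a_0$ we get
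\begin{equation}\label{ux}
u_x^2\le2a_0\sup_xu .
\end{equation}
Hence $\Psi$ stays uniformly Lipschitz in $x$. By $v_t=-v+u_{xx}+a_0$, the integral of $1/\Psi$ over any bounded interval stays bounded. Since $\int dx/|x|$ diverges, these two facts bound $\Psi$ from below on bounded intervals. The solution can then be continued, a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{T:split}}

We return to the time variable of \eqref{uv}. Put $T=\eps e^t$, $\psi=Tv=e^tV$ and $\tilde u=u/T^2$, so that
\begin{equation}\label{psi}
\psi_t=\eps\psi_{xx}+T\tilde u\psi^2 .
\end{equation}
Let $\psi^0=1/\Psi$, $\tilde u^0$ and $u^0=T^2\tilde u^0$ be given by Lemma \ref{L:wake} at the same value of $T$. Put $\|f\|_*=\sup|f|/E_{1.1}$ and $M=5+\sup_{T\le e^{t_*}}\|\psi^0\|_*$. We work on the largest interval $[0,t_1]\subset[0,|\ln\eps|+t_*]$ on which
\begin{equation}\label{boot2}
V\le2,\qquad \|\psi\|_*\le M .
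\end{equation}
Proposition \ref{P:head} applies there. We set $\xi(t)=\eps X(t/\eps)$, so that $\xi(0)=o(1)$ and $\dot\xi=c+o(1)$.

\emph{Step 1: Bounds in the wake.} Since $E_{0.9}$ is convex, comparison gives $\psi\ge\frac14E_{0.9}$ on $|x|\le\xi$. Let $\cW=\{|x|\le\xi(t)-16\eps|\ln\eps|\}$. On its parabolic boundary, $u\le C\eps^2\le CT^2E_{-1.8}$ by \eqref{screen} and Definition \ref{D:adm}. By \eqref{barrier}, $CT^2g_{1.8}$ is a supersolution for $u$. Thus
\begin{equation}\label{wb}
\tilde u\le CE_{-1.8},\qquad \tilde u\psi^2\le CE_{0.4}\le C\eps^{-1/2}\qquad\text{in }\cW .
\end{equation}
Write $\psi=\psi^{\rm h}+\psi^{\rm w}$, where $\psi^{\rm w}$ is the Duhamel integral of the part of the source in \eqref{psi} that lies in $\cW$. By \eqref{wb}, $0\le\psi^{\rm w}\le C\eps^{1/2}e^t$.

\emph{Step 2: The contribution of the fronts.} Fix $R$ large and let $\cD=\{|x|\le\xi(t)-R\eps\}$. The function $Y=e^{t-\xi/(8\eps)}\cosh(x/(8\eps))$ satisfies $Y_t-\eps Y_{xx}\le-Y/(10\eps)$. By \eqref{screen}, the source of $\psi^{\rm h}$ in $\cD$ lies between $0$ and $CY/\eps$. So in $\cD$ the function $\psi^{\rm h}$ is a supersolution of $\partial_t-\eps\partial_x^2$, and $\psi^{\rm h}+CY$ is a subsolution. On the parabolic boundary of $\cD$ both equal $e^t(1+O(e^{-R/8})+o(1))$.

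For $0\le\kappa\le2$ the heat evolution of $E_\kappa$ is $(1+o(1))E_\kappa$, because $\eps t\to0$. Consequently, if a constant $\alpha$ satisfies $\alpha E_\kappa(\xi(t))\ge e^t$ for all $t\le t_0$, then
\[
\psi^{\rm h}\le\big(1+O(e^{-R/8})+o(1)\big)\,\alpha E_\kappa\qquad\text{in }\cD\cap\{t\le t_0\}.
\]
The same holds with both inequalities reversed.

We use this twice, with $\eta$ arbitrarily small and $R$ arbitrarily large. First take $\kappa=1\mp\eta$ and $\alpha=e^{t_0}/E_\kappa(\xi(t_0))$. Together with Step 1, and with Proposition \ref{P:head} outside $\cD$, this proves \eqref{profile} on $[0,t_1]$. In particular $V\le1+o(1)$. Next take $\kappa=1\pm\eta$ and $\alpha=e^{\pm\eta}$. Together with $0\le\psi^{\rm h}\le2e^t$ outside $\cD$, this gives
\begin{equation}\label{free}
\|\psi^{\rm h}-E_1\|_*\le4e^{-t/20}+o(1).
\end{equation}

\emph{Step 3: Convergence.} Let $\cE(t_0)=\sup_{t\le t_0}(\|\psi-\psi^0\|_*-4e^{-t/20})_+$. By Lemma \ref{L:wake}, the difference $d=u-u^0$ satisfies, for $t\le t_0$,
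\[
\big|\tau\sigma^2d_t-d_{xx}+(v^2+\sigma^2)d\big|\le|\psi^2-(\psi^0)^2|\,\tilde u^0+o(1)\le C\big(\cE(t_0)+e^{-t/20}+o(1)\big)E_{0.2}.
\]
On the parabolic boundary of $\cW$ we have $|d|\le CT^2E_{-1.8}\le CT^2e^{-t/20}E_{-1.6}$. We compare $\pm d$ with $C(\cE(t_0)+e^{-t/20}+o(1))T^2g_{1.6}$, which increases with $t$, and obtain
\[
|\tilde u-\tilde u^0|\le C\big(\cE(t)+e^{-t/20}+o(1)\big)E_{-1.6}\qquad\text{in }\cW .
\]
The function $F=\tilde u^0(\psi^0)^2$ is bounded and Lipschitz in $x$. With \eqref{boot2} it follows that
\[
\|\mathbf 1_\cW\,\tilde u\psi^2-F\|_*\le C\big(\cE(t)+e^{-t/20}\big)+o(1).
\]
Now $\psi^0=E_1+\int_{-\infty}^tTF\,ds$. The heat semigroup is bounded in $\|\cdot\|_*$ and changes $F$ by $o(1)$. Also $\int_0^tTe^{-s/20}ds=o(1)$. From \eqref{free} we therefore get
\[
\cE(t)\le o(1)+C\int_0^t\eps e^s\cE(s)\,ds .
\]
Since $\int_0^t\eps e^s\,ds\le e^{t_*}$, Gronwall's inequality gives $\cE=o(1)$. Both bounds in \eqref{boot2} have been improved, so $t_1=|\ln\eps|+t_*$. The convergence to $v^0$ follows from $\cE=o(1)$, as $t_*$ is arbitrary. \qed

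\section{Self-Replication in the Wake}

In Sections 6 and 7, $(u,v)$ denotes the solution of \eqref{wake} with $a_0>0$. The substitution $(x,u,v)\to(a_0x,a_0u,v/a_0)$ and a shift of time reduce the proof of Theorem \ref{T:wake} to the case in which $W=1/v$ satisfies
\begin{equation}\label{W}
W_t=W-u,\qquad -u_{xx}+W^{-2}u=1,\qquad \lim_{t\to-\infty}e^{-t}W=e^{-\kappa|x|},
\end{equation}
for some $\kappa>0$. Since $v_t=-v+u_{xx}+1$, we have
\begin{equation}\label{mass}
v(x,t)=e^{\kappa|x|-t}+\int_{-\infty}^te^{s-t}\big(u_{xx}(x,s)+1\big)\,ds,\qquad u_{xx}+1\ge0 .
\end{equation}
There are two ways in which replication could fail. The activator might spread out smoothly, for instance at the homogeneous state $u=v=1$. Or it might retreat and leave ever larger empty intervals. We treat bounded and unbounded $u$ separately.

\subsection{Bounded substrate}

Suppose that $u$ is bounded. By \eqref{ux}, so is $u_x$. The function $e^{-t}W$ decreases to
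\[
\Phi(x)=e^{-\kappa|x|}-\int_\bR e^{-s}u(x,s)\,ds\ge0 ,
\]
and
\begin{equation}\label{rep}
W=\cK u+e^t\Phi,\qquad\text{where}\quad \cK f(t)=\int_t^\infty e^{t-s}f(s)\,ds .
\end{equation}
Let $Z$ be the closed set $\{\Phi=0\}$. Outside $Z$ we have $v\le e^{-t}/\Phi\to0$ locally uniformly. By Lemma \ref{L:wake}, $e^{-s}|u_x|\le Ce^{-|s|}$, so $\Phi-e^{-\kappa|x|}$ is $C^1$. Thus $\Phi$ has a concave corner at the origin and cannot have a minimum there. Hence $0\notin Z$.

\begin{lemma}[Unique continuation]\label{L:uc}
Let $u$ be bounded and $x_0\in Z$. Suppose that $\inf_{t\ge t_0}\cK u(x_0,t)>0$ for every $t_0$. Then $x_0$ is either an isolated point or an interior point of $Z$.
\end{lemma}

The proof is in Section 7. We deduce that $Z$ has measure zero. Let $x_0\in Z$ satisfy
\begin{equation}\label{thick}
\int_{Z\cap(x_0-1,x_0+1)}\frac{dx}{|x-x_0|}=\infty .
\end{equation}
For $t\ge t_0$, \eqref{mass} and \eqref{rep} give
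\[
\int_{Z\cap(x_0-1,x_0+1)}\frac{dx}{\cK u(x_0,t)+C|x-x_0|}\le\int_{x_0-1}^{x_0+1}v(x,t)\,dx\le C(x_0,t_0).
\]
So $\cK u(x_0,\cdot)$ is bounded away from zero on $[t_0,\infty)$. As $x_0$ is not isolated in $Z$, it is an interior point. Now \eqref{thick} holds at every density point of $Z$, and at the endpoints of every interval contained in $Z$. If $Z$ had positive measure, its interior would be nonempty, and no component of the interior could have an endpoint. Then $Z=\bR$, contrary to $0\notin Z$.

Choose $0\le\chi\le1$ in $C_c^2(\bR)$ so wide that $\int\chi>\|u\|_\infty\int|\chi''|$. Testing \eqref{mass} against translates of $\chi$ gives $L,b>0$ such that $v(\cdot,t)$ has mass at least $b$ in every interval of length $L$. Pick points $z_0<\dots<z_N$ outside $Z$ at mutual distances greater than $L$. Then $v(z_j,t)\to0$. On $[z_{j-1},z_j]$ the function $v(\cdot,t)$ has mass at least $b$ and tends to zero almost everywhere, so its maximum tends to infinity. This proves Theorem \ref{T:wake} when $u$ is bounded.

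\subsection{Unbounded substrate: voids}

Suppose now that $u$ is unbounded. For a large integer $n_*$ define $\nu$ by $\sup_{x\in\bR,\,t\le n_*}u=1/(2\nu)$, so that $\nu\to0$ as $n_*\to\infty$. From here on $o(1)$ refers to this limit, and all times are at most $n_*$. Replace $(x,u,W)$ by $(\sqrt\nu\,x,\nu u,\nu W)$, leaving $v$ unchanged. Then
\begin{equation}\label{scaled}
W_t=W-u,\qquad -u_{xx}+qu=1,\qquad q=\frac\nu{W^2},\qquad v=\frac\nu W,\qquad u\le\frac12,\qquad |u_x|\le1 .
\end{equation}
The identity \eqref{mass} still holds, with $\kappa/\sqrt\nu$ in place of $\kappa$.

\begin{definition}
An open interval $I$ is a \emph{void} at time $t$ if $u(\cdot,t)\ge\pi_I/8$ on $I$. We write $I^-$ for $I$ shortened by $\nu^2$ at each end.
\end{definition}

Voids have length less than $6$, and a subinterval of a void is a void. Voids persist backward in time.

\begin{lemma}\label{L:pers}
For $\eta>0$ there is $b=b(\eta)>0$ such that the following holds for small $\nu$. If $|I|\ge\eta$ and $u(\cdot,t)\ge\eta\pi_I$ on $I$, then at all times in $[t-2,t-1]$ we have $W\ge b\pi_I$ on $I$, and $I^-$ is a void.
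\end{lemma}

\begin{proof}
Constants depend on $\eta$. Write $\pi=\pi_I$ and $I=(l,r)$, and note that $|I|\le C$ and $\pi\asymp d_I$. At time $t$ we have $\eta\int_Iq\pi\le\int_I(u_{xx}+1)\le C$. Since $W_t\le W$, it follows that $\int_Iq\pi\le C$ at every time in $[t-2,t]$. At such a time put $k=\int_Iq\pi^2/\int_I\pi\le C$, and define $\omega$ by
\[
\pi^2\omega'=\int_l^x(k\pi-q\pi^2)=-\int_x^r(k\pi-q\pi^2),\qquad \inf_I\omega=0 .
\]
Fubini's theorem on each half of $I$ gives $\int_I|\omega'|\le C\int_I(k+q\pi)\le C$. The function $f=\pi e^{-\omega}/(1+k)$ satisfies
\[
-f''+qf=\frac{e^{-\omega}(1+k-\pi\omega'^2)}{1+k}\le1 .
\]
Hence $u\ge f\ge b\pi$ throughout $[t-2,t]$. For $s\in[t-2,t-1]$ we obtain $W(s)\ge\int_s^te^{s-s'}u(s')\,ds'\ge b\pi$.

At such a time $q\le C\nu/d_I^2$. Let $f_1$ solve $-f_1''+qf_1=1$ on $I^-$ with zero boundary values. Then $0\le f_1\le\min(u,\pi_{I^-})$. The Green's function of $-\partial_x^2$ on $I^-$ is at most $d_{I^-}$, so
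\[
\pi_{I^-}-f_1\le d_{I^-}\int_{I^-}q\pi_{I^-}\le C\nu|\ln\nu|\,d_{I^-}\le\tfrac12\pi_{I^-}. \qedhere
\]
\end{proof}

Overlapping voids can be \emph{merged}. Let $\hat I$ be the union of a void $I$ at time $t$, with $|I|\ge\eta$, and any family of voids at time $t$ that each overlap $I$ in length at least $\eta$. Then $u\ge\frac\eta{16}\min(d_{\hat I},\frac\eta2)$ on $\hat I$. By Lemma \ref{L:pers}, $\hat I^-$ is a void at time $t-1$ if $\nu$ is small.

The loss $\nu^2$ in Lemma \ref{L:pers} may accumulate, since we have no bound on the length of time involved. The next lemma, proved in Section 7, is independent of that length. It says that a large void can advance only into a neighboring void of comparable size.

\begin{lemma}[Pinning]\label{L:pin}
For $g\in(0,1)$ there is $\gamma\in(0,g/4)$ such that the following holds for every $\zeta\in(0,\gamma/100)$ and all $\nu$ small enough, depending on $g$ and $\zeta$. Call a void \emph{long} if its length is at least $\gamma$. Let $n_0<n_1$ be integers such that
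\begin{equation}\label{S}
\begin{gathered}
\text{for every integer $n\in[n_0,n_1)$ and every long void $J$ at time $n+1$,}\\
\text{$J^-$ lies in a void of length at least $2g$ at time $n$.}
\end{gathered}
\end{equation}
Then every point of a long void at time $n_1$ is within distance $12\zeta$ of a long void at time $n_0$.
\end{lemma}

\subsection{Counting the voids}

Let $F_j$ be the supremum, over integer times $n\le n_*$, of the measure of a union of at most $j$ voids at time $n$. Put $F_0=0$.

\begin{proposition}\label{P:count}
For every $j\ge1$ there is $g_j\in(0,1)$ such that $F_j-F_{j-1}\ge3g_j$ for all small $\nu$.
\end{proposition}

\begin{proof}
Since $u_{xx}\ge-1$, we have
\begin{equation}\label{arch}
u(x+h)\ge u(x)+u_x(x)h-\tfrac12h^2 .
\end{equation}
At a point where $u\ge\frac14$, this gives an interval $I$ with $|I|\ge\sqrt2$ and $u\ge\pi_I$. So $F_1\ge1$ by Lemma \ref{L:pers}.

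Assume the claim for $j$. Take $\gamma$ from Lemma \ref{L:pin} with $g=g_j$, and put $K=24j+2$ and $\zeta=\gamma/(100K)$. We show that $F_{j+1}-F_j\ge\zeta$ for small $\nu$. Suppose not. Choose a union $\Omega$ of $j$ voids at an integer time $n_1$ with $|\Omega|\ge F_j-\zeta$. For integers $n\le n_1$ consider two statements.
\begin{enumerate}
\item[(i)$_n$] At time $n$ there are voids $I_1,\dots,I_j$ whose union has measure at least $F_j-K\zeta$.
\item[(ii)$_n$] Every point of $\Omega$ is within $12\zeta$ of a long void at time $n$.
\end{enumerate}
In (i)$_n$ each $I_i$ has length at least $F_j-F_{j-1}-K\zeta>2g+2\nu^2$. In particular both statements hold for $n=n_1$.

Assume (i)$_n$, and let $J$ be a long void at time $n$. The part of $J$ outside $\bigcup I_i$ has measure at most $F_{j+1}-F_j+K\zeta\le\gamma/2$. So $J$ overlaps some $I_i$ in length at least $\gamma/(2j)$. Let $\hat I_i$ be the union of $I_i$ with all long voids that overlap it by this much. Then each $\hat I_i^-$ is a void of length at least $2g$ at time $n-1$. This verifies \eqref{S} for the step from $n$ to $n-1$. If (ii)$_n$ also holds, then
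\[
\Big|\bigcup\hat I_i^-\Big|\ge|\Omega|-2j(12\zeta+\nu^2)\ge F_j-K\zeta ,
\]
which is (i)$_{n-1}$. Once \eqref{S} is known between $n-1$ and $n_1$, Lemma \ref{L:pin} gives (ii)$_{n-1}$. By induction there are long voids at all integer times $n\le n_1$. This is impossible, because $u\to0$ uniformly as $t\to-\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:wake} for unbounded $u$]
Fix $N$ and put $g=g_N$. Choose $N$ voids at an integer time $n_1$ whose union has measure at least $F_N-\nu$, and shorten each by $2\nu$ at both ends. By repeated use of Lemma \ref{L:pers}, the resulting intervals $I_i=(l_i,r_i)$ are voids at all times in $[n_1-1/\nu,n_1-1]$. Their union has measure $F_N-o(1)$. By Proposition \ref{P:count}, each has a part of measure at least $2g$ that is not covered by the others.

Put $t_0=n_1-1/\nu+4$. We claim that $u(r_i,t)=o(1)$ uniformly for $t\in[t_0,n_1-1]$. Suppose instead that $u(r_i,t)\ge2\eta$, with $\eta>0$ fixed and $\nu$ arbitrarily small. Then $u\ge\eta$ on $[r_i-\eta,r_i+\eta]$. By Lemma \ref{L:pers}, $J=(l_i,r_i+\eta)^-$ is a void at an integer time $n\in[t-2,t-1]$. If the other $I_k$ cover less than half of $(r_i,r_i+\eta)$, then replacing $I_i$ by $J$ gives a union of measure greater than $F_N$. Otherwise one of them overlaps $J$ in length at least $\eta/(3N)$. Merging the two gives $N-1$ voids at time $n-1$ whose union has measure $F_N-o(1)>F_{N-1}$. Both cases are impossible, and the claim follows.

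Order the $I_i$ by their left endpoints, so that $r_{i+1}\ge r_i+2g$. By the claim, $I_i$ and $I_{i+1}$ overlap in length $o(1)$ at most. Hence for fixed $h<g/2$ the interval $[r_i-h,r_i+h]$ lies between the midpoints of $I_i$ and $I_{i+1}$. At time $t_1=n_1-2$, Lemma \ref{L:pers} gives $v\le C\nu$ at all these midpoints. On the other hand, $P=\int_{t_0}^{t_1}e^{s-t_1}u\,ds$ satisfies
\[
P(r_i)=o(1),\qquad P(r_i+h)\ge0,\qquad P(r_i-h)\ge(1-o(1))\,gh/16 .
\]
By \eqref{mass}, $v(\cdot,t_1)\ge P_{xx}$. So $v(\cdot,t_1)\ge g/(20h)$ somewhere in $[r_i-h,r_i+h]$. Taking $h$ and then $\nu$ small, we obtain $\cN_H(v(\cdot,t_1))\ge N-1$. This completes the proof of Theorem \ref{T:wake}, and with it that of Theorem \ref{T:main}.
\end{proof}

\section{Technical Estimates}

It remains to prove Lemmas \ref{L:uc} and \ref{L:pin}. The first needs analyticity in $x$, which we obtain by Angenent's parameter trick \cite{Ang}.

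\begin{lemma}\label{L:an}
For $x_0\ne0$ and all sufficiently negative $t$, the function $W(\cdot,t)$ is real analytic near $x_0$.
\end{lemma}

\begin{proof}
We use the form \eqref{Psi} and take $x_0>0$. Let $I=[x_0/2,2x_0]$, and let $\chi$ be smooth and compactly supported inside $I$, with $\chi(x_0)=1$. For small real $\zeta$, the pair $(\Psi,\tilde u)(x+\zeta\chi(x),T)$ solves on $I$
\[
\Psi_T=-\tilde u,\qquad -T^2\big((1+\zeta\chi')^{-1}\partial_x\big)^2\tilde u+\Psi^{-2}\tilde u=a_0,\qquad \Psi|_{T=0}=e^{-(x+\zeta\chi)/c}.
\]
The boundary values of $\tilde u$ are bounded and independent of $\zeta$, and we regard them as given. For the operator $-T^2\partial_x^2+E_2$ on $I$, the maximum principle bounds $\|\tilde u\|_\infty+T^2\|\tilde u\|_{C^2}$ by the right side and the boundary values, uniformly for $0<T\le1$. By a Neumann series, the elliptic problem above defines $\tilde u\in C(I)$ as a bounded holomorphic function of $(\zeta,\Psi)$ on a complex neighborhood of $(0,E_{-1})$ that is independent of $T$. Picard iteration shows that $\Psi$ is holomorphic in $\zeta$ for small $T$. For real $\zeta$ it is the given solution, by uniqueness. Evaluation at $x_0$ proves the lemma.
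\end{proof}

\begin{proof}[Proof of Lemma \ref{L:uc}]
Since $x_0\ne0$, we can fix $t_0$ such that $W(\cdot,t_0)$ is analytic near $x_0$. By \eqref{rep},
\[
u_{xx}=\frac u{(\cK u+e^t\Phi)^2}-1,
\]
and $\cK u\ge b$ for $t\ge t_0$ and $x$ near $x_0$. We compare $u$ with the solution of
\[
\hat u_{xx}=\frac{\hat u}{(\cK\hat u)^2}-1,\qquad (\hat u,\hat u_x)(x_0,\cdot)=(u,u_x)(x_0,\cdot).
\]
This is an analytic ordinary differential equation in $x$ with values in $C_b([t_0,\infty))$. Its solution is analytic, with $\cK\hat u\ge b$, on some interval $r:=|x-x_0|\le r_0\le1$. Hence $\hat\Phi=e^{-t_0}(W-\cK\hat u)(\cdot,t_0)$ is analytic there, and $\hat\Phi(x_0)=0$. The difference $d=u-\hat u$ satisfies
\[
|d_{xx}|\le C\big(|d|+|\cK d|+\min(1,e^t\Phi)\big),\qquad \Phi-\hat\Phi=-e^{-t_0}\cK d(\cdot,t_0).
\]
For an integer $n\ge2$ put $\beta=1-1/n$ and $\delta_n(x)=\sup_{t\ge t_0}e^{-\beta t}|d(x,t)|$. In this weighted norm $\cK$ has norm at most $n$, and $\min(1,e^t\Phi)\le e^{\beta t}\Phi^\beta$. Therefore
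\begin{equation}\label{volt}
\delta_n(x)\le C\int_{x_0}^x(x-x')\big(n\delta_n+\Phi^\beta\big)(x')\,dx',\qquad |\Phi-\hat\Phi|\le Cn\delta_n ,
\end{equation}
with $C$ independent of $n$. Let $M(r)=\max_{|x'-x_0|\le r}\Phi(x')$. Gronwall's inequality gives
\begin{equation}\label{gron}
\delta_n+|\Phi-\hat\Phi|\le C_nr^2M(r)^\beta .
\end{equation}

Suppose that $\hat\Phi$ vanishes at $x_0$ to finite order $k$, and take $n=k+1$. Then $M\le Cr^k+Cr^2M^\beta$, so $M\le C(r^k+r^{2n})\le Cr^k$. By \eqref{gron}, $\Phi-\hat\Phi=O(r^{k+1})$. So $x_0$ is an isolated zero of $\Phi$.

Otherwise $\hat\Phi\equiv0$. By \eqref{gron}, the suprema $S_n=\sup\Phi/r^{2n}$ and $S_n'=\sup\delta_n/r^{2n}$ over $0<r\le r_0$ are finite. From \eqref{volt},
\[
S_n'\le\frac{C(nS_n'+S_n^\beta)}{2n(2n-1)},\qquad S_n\le CnS_n' .
\]
For large $n$ this gives $S_n\le CS_n^\beta/n$, that is, $S_n\le(C/n)^n$. Letting $n\to\infty$, we conclude that $\Phi=0$ for $r\le r_0$.
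\end{proof}

\begin{proof}[Proof of Lemma \ref{L:pin}]
We use the variables of \eqref{scaled}. The constants $b$ and $C$ depend only on $g$, and $\gamma$ is chosen at the end. Suppose that the conclusion fails at some point, and translate this point to the origin. We show that an advancing edge must have a large mass of activator behind it, and then that the mass ahead of it is too large.

\emph{Step 1: The advancing edge.} Let $n_2\in(n_0,n_1]$ be the first integer time after $n_0$ at which a long void meets $[-\zeta,\zeta]$. By \eqref{S}, at time $n_2-1$ some void of length at least $2g$ meets $[-2\zeta,2\zeta]$ but not $[-\zeta,\zeta]$. After a reflection, its right endpoint $r_{n_2-1}$ lies in $[-2\zeta,-\zeta]$. We also have
\begin{equation}\label{slope}
u_x\le\gamma\qquad\text{on }[-\gamma,0]\times[n_0+1,n_2].
\end{equation}
Indeed, if $u_x(x,s)>\gamma$ there, then $u\ge\pi_I$ on $I=(x,x+2\gamma)$ by \eqref{arch}. So $I^-$ would be a long void meeting $[-\zeta,\zeta]$ at time $\lfloor s\rfloor-1\in[n_0,n_2)$.

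Put $\beta=g/32$. For $n=n_2-2,n_2-3,\dots$, as long as $n\ge n_0$ and $r_{n+1}\ge-12\zeta$, let $r_n$ be the largest $r\le r_{n+1}$ such that
\begin{equation}\label{cone}
u(x,n)\ge\beta(r-x)\qquad\text{for }-g\le x\le r .
\end{equation}
This inequality also holds for $n=n_2-1$ and $r=r_{n_2-1}$. At time $n+1$ it shows that $(r_{n+1}-g/2,r_{n+1})$ is a long void. The void at time $n$ supplied by \eqref{S} avoids the origin, so it contains $(-2g,r_{n+1}-\nu^2)$. Thus
\begin{equation}\label{cone2}
u(x,n)\ge2\beta(r_{n+1}-\nu^2-x)\qquad\text{for }x\ge-g ,
\end{equation}
and $d_n:=r_{n+1}-r_n\in[0,\nu^2]$. Since the conclusion of the lemma fails, the $r_n$ fall below $-12\zeta$ at some index $n\ge n_0$. Call $n$ \emph{active} if $n>n_0$ and $d_n$ is defined and positive. The intervals $[r_n,r_{n+1}]$ with $n$ active cover $[-11\zeta,-2\zeta]$. Their midpoints $y_n$ increase with $n$.

\emph{Step 2: Two bounds on the mass.} Let $n$ be active. By Lemma \ref{L:pers},
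\begin{equation}\label{Wlow}
W(x,n)\ge b(d_n+y_n-x)\qquad\text{on }[y_n-\zeta,y_n].
\end{equation}
We claim that $\int_{y_n-\zeta}^{y_n}(y_n-x)q(x,n)\,dx>\frac13$. By \eqref{cone2}, $u\ge\frac32\beta(y_n-x)$ on $[-g,y_n-\zeta]$. On $[y_n-\zeta,y_n]$ we have $u\ge f$, where $f''=qf$, $f(y_n-\zeta)=\frac32\beta\zeta$ and $f(y_n)=0$. By convexity, $f\le\frac32\beta(y_n-x)$ and $f'(y_n-\zeta)\le-\frac32\beta$. If the claim failed, we would get $f'\le-\beta$ throughout. Then \eqref{cone} would hold with $r=y_n>r_n$, a contradiction. The claim and \eqref{Wlow} give the first of the bounds
\begin{equation}\label{two}
\int_{y_n-\zeta}^{y_n}\frac{\nu\,dx}{W(x,n)}\ge b,\qquad \int_{-\gamma}^0\frac{\nu\,dx}{W(x,n)}\le4 .
\end{equation}

The second follows from \eqref{mass} and $|u_x|\le1$, provided the first term in \eqref{mass} is at most $1$ on $[-\gamma,0]$ at time $n$. To check this, apply Lemma \ref{L:pers} $\lceil1/\nu\rceil$ times to the void $(r_n-g/2,r_n)$. At time $n-\lceil1/\nu\rceil$ we find $v\le1$ at its midpoint, and so the first term in \eqref{mass} is at most $1$ there. At time $n$ and within distance $2$ of that midpoint, this term is at most $\exp(2\kappa/\sqrt\nu-1/\nu)\le1$.

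\emph{Step 3: A time-independent comparison function.} For active $n$ write
\[
W(x,n)=\bar u(x,n)+e^{n-n_2}W(x,n_2),\qquad \bar u(x,n)=\int_n^{n_2}e^{n-s}u(x,s)\,ds .
\]
By \eqref{slope}, $-1\le\bar u_x\le\gamma$ on $[-\gamma,0]$. For $x\le-3\zeta$ let $n(x)$ be the smallest active $n$ with $y_n\ge x$. Put
\begin{gather*}
\omega_n=d_n+\bar u(y_n,n),\qquad \omega(x)=\min_{n\text{ active}}\big(\omega_n+\gamma|x-y_n|\big),\\
\phi(x)=e^{n(x)-n_2}W(x,n_2),\qquad \mu=\omega+\phi,\qquad J=[-8\zeta,-4\zeta].
\end{gather*}

Let $y\in[-6\zeta,-5\zeta]$, and choose an active $n$ with $y\in[r_n,r_{n+1}]$. For $x\in[y_n-\zeta,y_n]\subset J$ we have $W(x,n)\ge\phi(x)$ and $W(x,n)\ge\bar u(y_n,n)-|x-y_n|$. With \eqref{Wlow} this gives $\mu(x)+|x-y|\le CW(x,n)$. By \eqref{two}, $\nu\int_J(\mu(x)+|x-y|)^{-1}dx\ge b$. Integrating in $y$, we obtain
\begin{equation}\label{left}
\nu\int_J\ln\Big(1+\frac\zeta\mu\Big)dx\ge b\zeta .
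\end{equation}

Now let $y\in[-9\zeta,-4\zeta]$, and choose $n$ attaining the minimum in $\omega(y)$. If $y+\omega(y)/\gamma\le x\le y+\zeta$, then $x>y_n$ and $n<n(x)$. Hence
\[
W(x,n)\le\omega_n+\gamma(x-y_n)+\phi(x)\le\omega(y)+\gamma(x-y)+\phi(x)\le\mu(x)+2\gamma(x-y),
\]
where the last inequality holds because $\omega$ is $\gamma$-Lipschitz. For the remaining $x\in[y,y+\zeta]$, a set of measure at most $\omega(y)/\gamma$, the right side is at least $\omega(y)$. By \eqref{two},
\[
\nu\int_y^{y+\zeta}\frac{dx}{\mu(x)+2\gamma(x-y)}\le4+\frac\nu\gamma\le5 .
\]
Integrating in $y$, we obtain
\begin{equation}\label{right}
\nu\int_J\ln\Big(1+\frac{2\gamma\zeta}\mu\Big)dx\le50\gamma\zeta .
\end{equation}
Since $\ln(1+\zeta/\mu)\le\ln(1+2\gamma\zeta/\mu)+|\ln\gamma|$, the estimates \eqref{left} and \eqref{right} imply $b\le50\gamma+4\nu|\ln\gamma|$. This is false if $\gamma<b/100$ and $\nu$ is small.
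\end{proof}

\section{Discussion: Replication without a fold}

The proof does not follow an orbit that leaves a fold of stationary pulses, and it does not track the individual births. It excludes the alternatives to replication. The spectral gap forces the fronts to lay down a profile that is analytic except at the site of the original pulse. Unique continuation then prevents a bounded wake from surviving on a set of positive measure, and pinning prevents a bounded number of voids from growing without limit. Both arguments use the divergence of $\int dx/|x|$. This is where the Gray--Scott nonlinearity enters: an activator in local equilibrium consumes substrate at the rate $u^{\theta}$, where $\theta$ is the exponent of \cite{BDKP}, and here $\theta=-1$.

Three questions remain open. First, we expect $u^0$ to be bounded, so that the second statement of Theorem \ref{T:wake} always applies, but we have not proved this, and we have no estimate of the times and places of the births. Second, our initial pulses have flanks close to the front. A global convergence theorem for the system $V_t=V_{yy}+UV^2$, $U_{yy}=UV^2$ would be the main step toward general data. Third, we do not show that the number of pulses tends to infinity for one fixed $\eps$. That would require control beyond the time at which the new pulses narrow to the width $\sqrt\eps$ and begin to move and interact.

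\end{document}
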